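\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\At}{\widetilde{\mathbf{A}}}
\newcommand{\fa}{\mathfrak{a}}
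\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}
\title[Mazur--Tate elements over number fields]{Iwasawa invariants of Mazur--Tate elements over number fields at split primes of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cohomological cuspidal automorphic representation of $\PGL_2$ over an arbitrary number field, and let $p\ge5$ be a prime that splits completely. With no hypothesis on $\pi$ above $p$, we show that the $p$-adic valuations of the critical values of its cyclotomic twists obey an Iwasawa-type formula with periodic coefficients. On each branch, the vanishing of these values eventually depends only on the parity of the layer. We deduce Rohrlich's non-vanishing theorem for $\pi$ when all weights are at least four, and formulae for the Iwasawa invariants of Mazur--Tate elements of modular elliptic curves at additive primes.
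\end{abstract}
\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\QQ$. Its Mazur--Tate elements $\theta_n(E)$ encode the values $L(E,\chi,1)$ for characters $\chi$ of $p$-power conductor \cite{MT}. At an ordinary prime, one bounded power series interpolates these values, and Weierstrass preparation gives their valuations. At a good supersingular prime, a three-term relation between the $\theta_n(E)$ takes its place. At an additive prime, this relation says only that $\theta_{n+1}(E)$ projects to zero. Nevertheless, the computations of Doyon--Lei \cite{DL} and of Lei--Pollack--Pratap \cite{LPP} show regular growth of the $\lambda$-invariants, including in potentially supersingular cases that their methods do not reach.

We prove that such regularity holds for all cohomological cusp forms on $\PGL_2$ over all number fields, at completely split primes $p\ge5$. Two difficulties arise that are absent over $\QQ$. First, no analogue of Kato's Euler system is available, and for most fields no global Galois representation is known. Second, the infinite unit group ties the places above $p$ together, so that their contributions may cancel.

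\subsection{Notation}
Throughout, $F$ is a number field of degree $d$ in which the prime $p\ge5$ splits completely, and $N$ denotes the norm from $F$ to $\QQ$. Fix embeddings of $\overline\QQ$ in $\mathbb C$ and $\Cp$, so that embeddings of $F$ correspond to places $v\mid p$. Normalise $\ord_p(p)=1$.

Fix primitive $p^n$-th roots of unity $\zeta_n$ with $\zeta_{n+1}^p=\zeta_n$. Let $\omega$ be the Teichm\"uller character, and put $\chi_n(a)=\zeta_n^{\log_pa}$. For $n\ge2$, the character $\chi_n$ has conductor $p^n$. For $\chi$ of conductor $p^n$, put $\tau(\chi)=\sum_a\chi(a)\zeta_n^a$. When $n\ge2$, this is $p^{n/2}$ times a root of unity.

Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\mathbb A_F)$, cohomological of weights $(2m_v+2)_{v\mid p}$, and put $m=\min_vm_v$. We view Dirichlet characters as Hecke characters of $F$ via $N$. The critical points of $L(s,\pi\otimes\chi)$ are $\frac12+j$ with $|j|\le m$. By \cite{Hida}, there are periods $\Omega_j^\pm$ such that, for $\chi$ of conductor $p^n$, the number
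\[
\cL_j(\chi)=p^{n\sum_v(m_v+j)}\,\tau(\chi)^d\,\frac{L(\frac12+j,\pi\otimes\overline\chi)}{\Omega_j^{\pm}},\qquad \pm=(-1)^j\chi(-1),
\]
is algebraic.

\subsection{Known results}
Over $\QQ$, the valuations at good non-ordinary primes were studied by Kurihara \cite{Kur}, Perrin-Riou \cite{PR}, Pollack \cite{Pol}, Sprung \cite{Spr} and Pollack--Weston \cite{PW}. At additive primes, \cite{LPP} treats potentially ordinary forms and quadratic twists of supersingular curves, under hypotheses on the Iwasawa invariants. Forr\'as and Lei \cite{FL} study CM curves at potentially supersingular primes. For $p\ge5$ with $p^2$ dividing the level, He and Yan \cite[Theorem 1.6]{HY} bound the least valuation in each layer, assuming a conjecture on cusps.

Rohrlich \cite{Roh1} proved that, for $F=\QQ$, almost all cyclotomic twists have non-zero central value. Over other fields, he obtained non-vanishing twists by letting the primes in the conductor vary \cite{Roh2}. When $\pi$ is ordinary above $p$ and $m\ge1$, a bounded $p$-adic $L$-function carries non-vanishing from $s=\frac32$ to $s=\frac12$; see Dimitrov--Januszewski--Raghuram \cite{DJR}. That argument does not apply to an unbounded $p$-adic $L$-function, which can have infinitely many zeros.

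\subsection{Main results}

\begin{lthm}[Theorem \ref{main}]\label{A}
Fix an integer $i$, and let $n$ run through the integers of a given parity. Exactly one of the following holds.
\begin{enumerate}
\item $\cL_j(\omega^{i-j}\chi_n)=0$ for all $|j|\le m$ and all $n\gg0$.
\item There are an integer $M\ge1$ and rational numbers $\mu_j(n)$, $\lambda_j(n)$, depending only on $j$ and on $n$ modulo $M$, such that
\[
\ord_p\cL_j(\omega^{i-j}\chi_n)=\mu_j(n)+\frac{\lambda_j(n)}{p^n}
\]
for all $|j|\le m$ and all $n\gg0$.
\end{enumerate}
\end{lthm}

The components $\pi_v$ may have any slope and may be supercuspidal, and nothing is assumed about the Hecke eigenvalues modulo $p$. Since the alternative is the same for all $j$, we obtain the following.

\begin{lthm}[Theorem \ref{rohrlich}]\label{B}
If all weights of $\pi$ are at least $4$, then $L(\frac12,\pi\otimes\chi)\neq0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
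\end{lthm}

In weight two, we obtain formulae for the Mazur--Tate elements $\theta_{n,i}(E)$ defined in \S\ref{ss:MT}.

\begin{lthm}[Theorem \ref{MTthm}]\label{C}
Suppose that $\pi$ is attached to an elliptic curve $E/F$ with additive reduction at some place above $p$. For $n$ of a given parity, either $\theta_{n,i}(E)=0$ for all $n\gg0$, or there are periodic rational sequences $\mu_n,a_n,b_n$ such that, for $n\gg0$,
\[
\mu(\theta_{n,i}(E))=\mu_n,\qquad \lambda(\theta_{n,i}(E))=a_n\,p^{n-1}+b_n.
\]
\end{lthm}

The proof has three steps. We first show that the modular symbol of $\pi$ factors through a tensor product of $p$-adic Banach representations, which are irreducible at the non-ordinary places. This supplies local Galois representations without using a global one. Next, a stationary phase argument expresses $\cL_j(\omega^{i-j}\chi_n)$, up to an error tending to zero, as a Hodge--Tate period paired with the $n$-th inverse Frobenius iterate of a fixed vector. The valuation of such a pairing follows a periodic formula. Finally, we show that every cancellation between the places comes from a quadratic twist, and that these cancellations are exact.

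Relating modular symbols to unitary completions goes back to Emerton \cite{Em}. Over $\QQ$, see also Rodrigues Jacinto \cite{RJ} and Colmez--Wang \cite{CW}. Our homological set-up follows Spie\ss\ \cite{Spi}, and our local tools are those of Colmez \cite{Col1,Col2} and Pa\v sk\=unas \cite{Pas}.

\begin{remark}
We do not determine $M$ or the constants, and we do not treat places of higher degree above $p$. When $m=0$, we cannot exclude alternative (1) of Theorem \ref{A} for general $F$. For $F=\QQ$, Rohrlich's theorem excludes it, so Theorem \ref{C} applies unconditionally to the potentially supersingular curves tabulated in \cite{LPP}.
\end{remark}

\subsection{Organisation}
Modular symbols are reviewed in \S\ref{s:ms} and extended to Banach representations in \S\ref{s:compl}. The local asymptotics are proved in \S\ref{s:local}, and the main theorems in \S\ref{s:proofs}.

\section{Modular symbols and Mazur--Tate elements}\label{s:ms}

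Let $K\subset\Cp$ be a finite extension of $\Qp$, with integers $\cO$, uniformiser $\varpi$ and residue field $k$. We shall enlarge it finitely many times. Put $G_v=\PGL_2(F_v)=\PGL_2(\Qp)$, $u(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $t(a)=\left(\begin{smallmatrix}a&0\\0&1\end{smallmatrix}\right)$. Compact induction is denoted by $\ind$.

\subsection{Coefficients at $p$}
Let $W_v=\Sym^{2m_v}\cO^2\otimes\det^{-m_v}$, with basis $w_j=\mathbf e_1^{m_v-j}\mathbf e_2^{m_v+j}$ for $|j|\le m_v$. Thus $t(a)w_j=a^{-j}w_j$.

We call $v$ \emph{ordinary} if $U=p^{m_v}\sum_{b=0}^{p-1}u(b)t(p)$ has a $p$-adic unit eigenvalue $\alpha_v$ on $\pi_v^{u(\Zp)}$. In that case, choose an $\alpha_v$-eigenvector $\nu_v$ on which $t(\Zp^\times)$ acts by a character $\xi_v$. Let $J_v\subset G_v$ be the compact open subgroup of type $\Gamma_0(p^c)$, with $c\ge1$ so large that it acts on $\nu_v$ by a character, again written $\xi_v$. If $v$ is not ordinary, let $\nu_v$ be the newvector, $J_v$ its level group, and $\xi_v=1$. In both cases, the Kirillov function of $\nu_v$ is supported in $\Zp$, and we normalise its value at $1$ to be $1$.

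Let $[1]$ be the canonical generator of $\ind_{J_v}^{G_v}\xi_v$. Let $\cP_v\cong\ind_{J_v}^{G_v}(\xi_v\otimes W_v)$ be the $\cO[G_v]$-span of $[1]\otimes W_v$ in $(\ind_{J_v}^{G_v}\xi_v)\otimes W_v[1/p]$. For $\chi$ of large conductor $p^n$, define
\[
\eta_v(\chi,j)=p^{nm_v}\sum_{a\in(\ZZ/p^n)^\times}\chi\xi_v(a)\,\bigl(u(a)t(p^n)[1]\bigr)\otimes w_j\ \in\ \cP_v\otimes\cO[\chi].
\]
For $a\in\Zp^\times$, the element $t(a)$ acts on it by $\chi(a)^{-1}a^{-j}$. Put $\cP=\bigotimes_v\cP_v$ and $\eta(\chi,j)=\bigotimes_v\eta_v(\chi,j)$. We write $\chi x^j$ for the character $a\mapsto\chi(a)a^j$ of $\Zp^\times$.

\subsection{Modular symbols}
Fix $i$, and put $\varepsilon=(\operatorname{sgn}N\det)^i$. Let $\mathrm{St}$ be the group of degree zero divisors on $\mathbb P^1(F)$, and let $J^p$ be the level group of the newvector of $\pi$ away from $p$. For an $\cO[\prod_vG_v]$-module $\cF$, set
\[
H_q(\cF)=H_q\bigl(\PGL_2(F),\ \mathrm{St}\otimes\varepsilon\otimes\ZZ[\PGL_2(\mathbb A_{F}^{p\infty})/J^p]\otimes\cF\bigr).
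\]
The unramified Hecke operators away from $p$ act on this homological functor. Let $\bH_q(\cP)$ be the generalised eigenspace of $\pi$ in $H_q(\cP)[1/p]$.

Let $\cU\cong\ZZ^r$ be a subgroup of finite index in $\cO_F^\times$ consisting of totally positive units. Let $\fa$ run through ideals prime to $p$ that represent the narrow class group, viewed as ideles. If $\eta\in\cF^{t(\cU)}$, then $((0)-(\infty))\otimes t(\fa)J^p\otimes\eta$ is $\cU$-invariant. Its cap product with the fundamental class of $\cU$ defines a map, natural in $\cF$,
\[
\Sigma_\fa:\cF^{t(\cU)}\longrightarrow H_r(\cF).
\]
Elements of $\cU$ have norm $1$, so they fix $\eta(\chi,j)$.

\begin{proposition}\label{birch}
\begin{enumerate}
\item The $\cO$-module $H_q(\cF)$ is finitely generated whenever $\cF$ is compactly induced from an $\cO$-finite representation of a compact open subgroup.
\item We have $\bH_q(\cP)=0$ for $q<r$. The dual of $\bH_r(\cP)$ is $\bigotimes_v\Hom_{J_v}(\xi_v,\pi_v)$, compatibly with the Hecke operators at $p$.
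\item Let $\Phi$ be the functional corresponding to $\bigotimes_v\nu_v$. After rescaling the periods, for $\chi$ of large $p$-power conductor with $(-1)^j\chi(-1)=(-1)^i$, we have, up to a root of unity,
\begin{equation}\label{eq:birch}
\cL_j(\chi)=\sum_\fa(\chi x^j)(N\fa)^{-1}\,\Phi\bigl(\Sigma_\fa\,\eta(\chi,j)\bigr).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
These facts are classical. Let $F$ have signature $(r_1,r_2)$. By Shapiro's lemma, the groups in (1) are finite sums of Steinberg homology groups of arithmetic groups. Borel--Serre duality \cite{BS} gives (1), and identifies $H_q$ rationally with cohomology in degree $2r_1+3r_2-1-q$. Thus $q=r$ corresponds to the top cuspidal degree $r_1+2r_2$. Part (2) is then the Eichler--Shimura--Harder isomorphism \cite{Har}, together with strong multiplicity one.

Under this isomorphism, $\Phi(\Sigma_\fa\eta)$ is an integral over $\cU\backslash\mathbb R_{>0}^{r+1}$, which depends only on the image of $\eta$ in $\bigotimes_v\pi_v\otimes W_v$. The sum in (3) is Hecke's global zeta integral at $\frac12+j$. Its archimedean factor is non-zero and depends only on $j$ and $\varepsilon$; see \cite{Hida} and \cite{BW}. At $v\mid p$, the Kirillov function of $\sum_a\chi\xi_v(a)u(a)t(p^n)\nu_v$ is supported on $p^{-n}\Zp^\times$, where it equals $\tau(\chi\xi_v)\chi^{-1}(p^ny)$. Hence the local factor is $p^{n(m_v+j)}\tau(\chi\xi_v)$.
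\end{proof}

\subsection{Mazur--Tate elements}\label{ss:MT}
Suppose that $\pi$ is attached to an elliptic curve $E/F$. In this subsection, use the newvector at every place above $p$, and take $\Phi$ to be $\QQ$-rational. For $x\in(\ZZ/p^n)^\times$, let $\eta_{n,x}$ be the sum of the vectors $\bigotimes_vu(a_v)t(p^n)[1]$ over all $(a_v)\in(\cO_F/p^n)^\times$ of norm $x$. Put
\[
\vartheta_n(E)=\sum_{\fa,x}\Phi(\Sigma_\fa\eta_{n,x})\,[x/N\fa]\in\QQ[(\ZZ/p^n)^\times].
\]
Let $\theta_{n,i}(E)\in\Qp[T]/((1+T)^{p^n}-1)$ be the $\omega^i$-component of $\vartheta_{n+1}(E)$, where $1+T=[1+p]$. Represent it by a polynomial of degree less than $p^n$. Its $\mu$-invariant is the least valuation of a coefficient, and its $\lambda$-invariant is the first index at which this valuation occurs.

\begin{lemma}\label{mulambda}
If $E$ has additive reduction at some $v\mid p$, $n\ge1$ and $\theta=\theta_{n,i}(E)\ne0$, then
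\[
p^{n-1}\le\lambda(\theta)<p^n,\qquad \ord_p\chi_{n+1}(\theta)=\mu(\theta)+\frac{\lambda(\theta)}{p^{n-1}(p-1)}.
\]
\end{lemma}

\begin{proof}
Since $U\nu_v=0$, characters of conductor dividing $p^n$ kill $\vartheta_{n+1}(E)$. So $\theta=((1+T)^{p^{n-1}}-1)g(T)$ with $\deg g<p^{n-1}(p-1)$. Then $\mu(\theta)=\mu(g)$ and $\lambda(\theta)=p^{n-1}+\lambda(g)$. The non-zero terms of $\chi_{n+1}(g)$ have distinct valuations, the least being $\mu(g)+\lambda(g)/(p^{n-1}(p-1))$.
\end{proof}

\section{Preliminaries: Completions of modular symbols}\label{s:compl}

\subsection{Smooth torsion representations}
Write $G=\PGL_2(\Qp)$. For an irreducible $k$-representation $\sigma$ of $\PGL_2(\Zp)$, let $I_\sigma$ be its compact induction to $G$. We use the following results of Barthel--Livn\'e \cite{BL} and Breuil \cite{Br}.

We have $\End_G(I_\sigma)=k[\mathsf T]$. For $P\ne0$, the map $P(\mathsf T)$ is injective, and its cokernel is admissible of finite length. Every non-zero subrepresentation of $I_\sigma$ contains some $P(\mathsf T)I_\sigma\neq0$. Over $\overline k$, every irreducible representation is a character, a twisted Steinberg representation, or some $I_\sigma/(\mathsf T-\lambda)$.

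Consequently, every finitely generated smooth torsion $\cO[G]$-module has a finite filtration whose graded pieces are irreducible or of the form $I_\sigma$. We call a submodule \emph{cofinite} if the quotient has finite length. The next lemma is a form of the Artin--Rees property of Dotto--Emerton--Gee \cite{DEG}.

\begin{lemma}\label{AR}
Let $\cM$ be a finitely generated smooth torsion $\cO[G]$-module.
\begin{enumerate}
\item If $\cM'\subset\cM$, then every cofinite submodule of $\cM'$ contains $\cN\cap\cM'$ for some cofinite $\cN\subset\cM$.
\item Let $(h_q)$ be an $\cO$-linear homological functor such that all $h_q(I_\sigma)$ are finite. Then $h_q(\cM)=\varprojlim h_q(\cM/\cN)$, where $\cN$ runs through the cofinite submodules.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After dividing by the given submodule, we must show that a finite length $\cQ\subset\cM$ meets some cofinite $\cN$ trivially. We induct on the number of pieces $I_\sigma$ in a filtration of $\cM/\cQ$. If there are none, take $\cN=0$. Otherwise, enlarge $\cQ$ so that the first piece is $\cM_1/\cQ=I_\sigma$. Since $\cQ$ is admissible, the group $\mathrm{Ext}^1_G(I_\sigma,\cQ)=\mathrm{Ext}^1_{\PGL_2(\Zp)}(\sigma,\cQ)$ is finite, so it is killed by some $P(\mathsf T)\neq0$. Thus $P(\mathsf T)I_\sigma$ lifts to a cofinite $\cN_1\subset\cM_1$ with $\cN_1\cap\cQ=0$. Apply the induction hypothesis to $\cM_1/\cN_1\subset\cM/\cN_1$.

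(2) It suffices to show that the inverse system $(h_q(\cN))_\cN$ is pro-zero. By (1), this property is stable under extensions. It is clear if $\cM$ has finite length. If $\cM=I_\sigma$, the submodules $P(\mathsf T)I_\sigma\cong I_\sigma$ are cofinal, and some non-zero polynomial in $\mathsf T$ kills $h_q(I_\sigma)$.
\end{proof}

By a \emph{lattice} at $v$ we mean an $\cO$-flat $\cO[G_v]$-module $\cF_v$ such that each $\cF_v/\varpi^a$ is smooth and finitely generated. For a tensor product $\cF=\bigotimes_v\cF_v$ of lattices, the groups $H_q(\cF/\varpi^a)$ are finite. Indeed, finiteness has the two-out-of-three property in each variable, and it holds for compact inductions by Proposition \ref{birch}(1). It therefore holds for the $I_\sigma/(\mathsf T-\lambda)$, for characters (by the chain complex of the tree), and hence for twisted Steinberg representations.

It follows that $\widehat H_q(\cF)=\varprojlim_aH_q(\cF/\varpi^a)$ is finitely generated over $\cO$. Let $\bH_q(\cF)$ be the generalised eigenspace of $\pi$ in $\widehat H_q(\cF)[1/p]$. For $\cF=\cP$, this agrees with the earlier definition. We call $\cF$ \emph{minimal} if $\bH_q(\cF)=0$ for $q<r$ and $\dim\bH_r(\cF)=1$. Finally, let $\cF_v^*=\Hom_\cO(\cF_v,\cO)$, with its compact weak topology.

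\subsection{Ordinary places}
If $v$ is ordinary, then $[1]\otimes w\mapsto(U[1])\otimes w$ defines an endomorphism $U$ of $\cP_v$. Put $\cF_v=\cP_v/(U-\alpha_v)$.

\begin{lemma}\label{ordinary}
The map $U-\alpha_v$ is injective, and $\cF_v$ is a lattice. There is a continuous linear map $a_v:\cF_v^*\to\cO[[\Zp^\times]]$ such that
\[
z(\eta_v(\chi,j))=(-1)^{m_v+j}\alpha_v^n\cdot a_v(z)(\chi x^j).
\]
\end{lemma}

\begin{proof}
View $G_v/J_v$ as a set of oriented paths in the tree. The operator $U$ moves each path one step forward. If $Uy=\alpha_vy$ in $\cP_v/\varpi$, then every path in the finite support of $y$ has a predecessor in that support, so $y=0$. This proves the first assertion.

The vectors $\mathsf m_j(a+p^n\Zp)=\alpha_v^{-n}p^{nm_v}(u(a)t(p^n)[1])\otimes w_j$ form a distribution with values in $\cF_v$. Expanding $u(-a)w_j$ gives
\[
\mathsf m_j(a+p^n\Zp)\equiv(-a)^{m_v+j}\,\mathsf m_{-m_v}(a+p^n\Zp)\pmod{p^n}.
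\]
Take $a_v(z)$ to be the restriction to $\Zp^\times$ of the measure $\xi_vx^{m_v}\cdot z(\mathsf m_{-m_v})$.
\end{proof}

\subsection{Non-ordinary places}
An absolutely irreducible admissible unitary Banach representation of $G$ is called \emph{ordinary} if it is a subquotient of a unitary principal series. We use the following results of Pa\v sk\=unas \cite[\S1]{Pas}, valid for $p\ge5$ after enlarging $K$.
\begin{itemize}
\item The smooth $\cO[G]$-modules of finite length decompose into blocks, each with finitely many irreducible objects. Each block is equivalent to the category of finite length modules over a ring $A$. The centre $R$ of $A$ is complete local Noetherian, and $A$ is finite over $R$.
\item Up to isogeny, $\cO$-finite $A$-modules correspond to admissible unitary Banach representations of finite length with reduction in the block.
\item For a maximal ideal $\fn$ of $R[1/p]$, either all irreducible Banach representations killed by $\fn$ are ordinary, or there is just one, and it is not ordinary.
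\end{itemize}
The locally algebraic vectors of an ordinary representation form a subquotient of the corresponding locally algebraic induction \cite[\S12]{Pas}. So if $\pi_v\otimes W_v$ is one of their constituents, then $v$ is ordinary.

\begin{proposition}\label{lift}
Let $v$ be non-ordinary. Let $\cF'$ be a tensor product of lattices at the other places above $p$, such that $\cP_v\otimes\cF'$ is minimal. There are an absolutely irreducible non-ordinary Banach representation $\Pi_v$, with unit ball $\cF_v$, and a map $\cP_v\to\cF_v$, such that $\cF_v\otimes\cF'$ is minimal and the induced map on $\bH_r$ is an isomorphism.
\end{proposition}

\begin{proof}
Put $h_q(\cQ)=H_q(\cQ\otimes\cF')$. For each block, extend $h_q$ to finitely generated $A$-modules by taking the limit over their finite length quotients. This gives an $R$-linear homological functor $\widehat h_q$, because the groups involved are finite and $R$ is Noetherian. When $\widehat h_q[1/p]$ is finite-dimensional, write $\bh_q$ for its generalised eigenspace of $\pi$.

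For each block, let $\mathsf M$ be the limit of the $A$-modules attached to the finite length quotients of $\cP_v$ in that block. It is finitely generated, since its cosocle is finite. By Lemma \ref{AR}(2), $\widehat H_q(\cP_v\otimes\cF')$ is the product of the $\widehat h_q(\mathsf M)$ over all blocks. Only finitely many factors are non-zero. Choose the block for which $\bh_r(\mathsf M)\ne0$, and let $\fn\subset R$ be the annihilator of this line.

We claim that $\mathsf M$ is Cohen--Macaulay of dimension two over $R$. Completion is exact by Lemma \ref{AR}(1). Hence $\mathsf M$ is $\cO$-flat, and $\mathsf M/\varpi$ is filtered by completions of modules $I_\sigma$. A non-zero such completion is finite free over $k[[P(\mathsf T)]]$ for some non-constant $P$, and this action commutes with $R$. So it has dimension one and no non-zero finite $R$-submodule. This proves the claim.

Since $R/\fn$ has dimension one, $\fn$ contains an $\mathsf M$-regular element $g$. Then $(\mathsf M/g)[1/p]$ is finite-dimensional. Let $\Pi'$ be its $\fn$-primary part. The long exact sequence gives $\bh_q(\Pi')=0$ for $q<r$, and $\bh_r(\mathsf M)\cong\bh_r(\Pi')$.

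The algebra $\End_{G_v}(\cP_v)$ acts $A$-linearly on $\Pi'$. It acts on $\bh_r(\Pi')$ by the character attached to $\pi_v^{J_v}$. This character therefore occurs in $\Pi'$, and hence in its cosocle. So it occurs in $\Hom_{G_v}(\cP_v,\Pi_v)$ for some irreducible quotient $\Pi_v$ of $\Pi'$. Thus $\pi_v\otimes W_v$ is a constituent of the locally algebraic vectors of $\Pi_v$, and $\Pi_v$ is not ordinary. In particular, all constituents of $\Pi'$ are isomorphic to $\Pi_v$.

Let $q$ be least with $\bh_q(\Pi_v)\neq0$. Then $q\le r$, because $\bh_r(\Pi')\ne0$. The functor $\bh_{q-1}$ kills the kernel of $\Pi'\to\Pi_v$, so $\bh_q(\Pi')\to\bh_q(\Pi_v)$ is onto. This forces $q=r$, and the map is an isomorphism.
\end{proof}

\begin{theorem}\label{banach}
There are lattices $\cF_v$, as in Lemma \ref{ordinary} at ordinary places and as in Proposition \ref{lift} at the others, and elements $z_\fa\in(\widehat\bigotimes_v\cF_v^*)[1/p]$, such that $\Phi(\Sigma_\fa\eta)=z_\fa(\eta)$ for all $\eta\in\cP^{t(\cU)}$.
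\end{theorem}

\begin{proof}
First replace $\cP_v$ by $\cF_v$ at the ordinary places. The Kirillov model shows that $\nu_v$ spans the $\alpha_v$-eigenspace in $\Hom_{J_v}(\xi_v,\pi_v)$. By Proposition \ref{birch}(2) and the long exact sequences for the $U-\alpha_v$, the resulting product is minimal, and $\Phi$ factors through its $\bH_r$. Then apply Proposition \ref{lift} at each remaining place. We find that $\Phi$ factors through $\widehat H_r(\cF)[1/p]$, where $\cF=\bigotimes_v\cF_v$.

Let $\widehat\cF$ be the $p$-adic completion of $\cF$. The limit of the maps $\Sigma_\fa$ for $\cF/\varpi^a$ sends $\widehat\cF^{t(\cU)}$ to $\widehat H_r(\cF)$. Its composite with $\Phi$ is a bounded functional. It extends to $\widehat\cF$ by the Hahn--Banach theorem.
\end{proof}

\section{Asymptotics at a non-ordinary place}\label{s:local}

\subsection{Evaluation at inverse Frobenius iterates}
Let $\At=W(\Cp^\flat)$ and $\At^+=W(\cO_{\Cp^\flat})$. Put $X=[(\zeta_n)_n]-1$. For $c>0$, let
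\[
\At_c=\Bigl\{\sum_{a\ge0}p^a[x_a]\ :\ \ord^\flat(x_a)\ge-c(a+1)\Bigr\}.
\]
This is an $\At^+$-module, and $\varphi(\At_c)=\At_{pc}$. The union of the $\At_c$ is the ring of overconvergent elements. For $x\in\At_c$ and $p^n\ge2c$, put
\[
x(n)=\sum_ap^a\bigl(x_a^{1/p^n}\bigr)^\sharp\in\Cp.
\]
This is the image of $\varphi^{-n}x$ under Fontaine's homomorphism. We have
\begin{equation}\label{eq:est}
\ord_px(n)\ge(a-1)/2\qquad\text{if }x\in\At_c\cap p^a\At\text{ and }p^n\ge2c.
\end{equation}

Let $n$ run through a residue class modulo $2[K:\Qp]$. Let $\mathcal S$ be the ring of bounded sequences $(y_n)_{n\gg0}$ in $\Cp$, modulo null sequences. It is complete for $\liminf\ord_py_n$. For overconvergent $x\in\At$, we have $\liminf\ord_px(n)\ge0$. So $x\mapsto(x(n))_n$ extends by continuity to a $K$-algebra homomorphism
\[
\Theta:K\otimes_{\Zp}\At\longrightarrow\mathcal S.
\]
The source is a product of fields, and its idempotents have constant values on our residue class. Hence $\Theta$ factors through one of these fields, say $\bB$. It is complete, with uniformiser $\varpi$ and residue field $\Cp^\flat$. Let $\breve K\subset\Cp$ be the completed maximal unramified extension of $K$.

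\begin{proposition}\label{frob}
Let $\mathcal V$ be a finite-dimensional $K$-vector space. Let $\rho:\mathcal V\to\Cp$ be a $K$-linear map whose extension to $\mathcal V\otimes_K\breve K$ is injective. Let $x\in\mathcal V\otimes_K\bB$ be non-zero, and let $(y_n)$ represent $(\rho\otimes\Theta)(x)$. Then $\ord_py_n=\mu(n)+\lambda(n)/p^n$ for $n\gg0$, where $\mu(n)$ and $\lambda(n)$ are rational and periodic.
\end{proposition}

\begin{proof}
As $\breve K$ is complete and discretely valued, $\rho(\mathcal V\otimes\breve K)$ has an orthogonal basis $(b_h)$, which we scale so that $0\le\ord_pb_h<\ord_p\varpi$. These valuations are distinct, because $\breve K$ and $\Cp$ have the same residue field. Write $x=\sum_le_l\otimes x_l$ in a basis of $\mathcal V$, and $\rho(e_l)=\sum_hc_{lh}b_h$. The matrix $(c_{lh})$ is invertible over $\breve K$.

Evaluation at $n$ maps the image of $K\otimes W(\overline{\mathbb F}_p)$ in $\bB$ isometrically onto $\breve K$. Let $c^{[n]}$ be the preimage of $c\in\breve K$. Modulo any power of $p$, it is periodic in $n$. Put
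\[
x_h^{[n]}=\sum_lc_{lh}^{[n]}x_l\in\bB.
\]
Since $(c_{lh})$ is invertible and $x\neq0$, there is an integer $B$ with $\min_h\ord_px_h^{[n]}\le B$ for all $n$.

Restrict $n$ to a class modulo a sufficiently divisible integer. Then the $c_{lh}^{[n]}$ are constant to any prescribed precision. So there are finite sums $x'_h=\sum_a\varpi^a[x_{h,a}]$, independent of $n$, with $x'_h\equiv x_h^{[n]}\pmod{p^{B+2}}$ and
\[
\liminf_n\ \ord_p\Bigl(y_n-\sum_hb_h\,x'_h(n)\Bigr)\ge B+2.
\]
If $\varpi^a[x_{h,a}]$ is the first non-zero term of $x'_h$, then for $n\gg0$,
\[
\ord_p\bigl(b_h\,x'_h(n)\bigr)=\ord_p(b_h\varpi^a)+\ord^\flat(x_{h,a})/p^n.
\]
The numbers $\ord_p(b_h\varpi^a)$ are distinct, and the least of them is smaller than $B+1$. The corresponding term determines $\ord_py_n$.
\end{proof}

\subsection{Recollections on $(\varphi,\Gamma)$-modules}
Fix a non-ordinary place $v$. By \cite{Pas} and \cite[\S VI.6]{Col2}, $\Pi_v$ corresponds to an absolutely irreducible two-dimensional representation $V=V_v$ of $G_{\Qp}$. Its determinant is cyclotomic, and it is de Rham with Hodge--Tate weights $-m_v$ and $m_v+1$.

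Let $D\subset V^\circ\otimes_{\Zp}\At$ be the \'etale $(\varphi,\Gamma)$-module of a stable lattice $V^\circ$, and let $D^\dagger$ be its overconvergent part. Write $\Gamma=\{\sigma_a:a\in\Zp^\times\}$. As usual, $\psi$ is the left inverse of $\varphi$, and $D$ carries the weak topology.

Put $K_n=K\otimes_{\Qp}\Qp(\zeta_n)$, and let $\iota:K_n\to\Cp$ be multiplication. Choose a basis $\delta_1,\delta_2$ of $D_{\mathrm{dR}}(V)$ with $\delta_2\in\mathrm{Fil}^0$. For $f\in D^\dagger$ and $n$ large, the localisation $\varphi^{-n}f$ lies in $t^{m_v+1}K_n[[t]]\delta_1\oplus t^{-m_v}K_n[[t]]\delta_2$. Let $c_{n,h}(f)$ be its coefficient of $t^{h-m_v}\delta_2$. For $\chi$ of conductor $p^n$ and $h=m_v+j$, define
\[
\ell_{\chi,j}(f)=\frac{h!\,p^{nh}}{\tau(\chi^{-1})}\sum_{a\in(\ZZ/p^n)^\times}\chi^{-1}(a)\,\iota\bigl(\sigma_ac_{n,h}(f)\bigr).
\]
This functional kills the image of $\varphi$, and $\ell_{\chi,j}(\sigma_af)=\chi(a)a^j\ell_{\chi,j}(f)$.

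Projection onto the Hodge--Tate component of weight $-m_v$ gives a non-zero $K$-linear map $\rho=\rho_v:V\to\Cp$. It is $G_K$-equivariant up to a cyclotomic twist, and $\iota c_{n,0}(f)=\rho(f(n))$.

Put $T=\sigma_{1+p}-1$ and $\Lambda_c=\cO[\mu_{p-1}][[T,p/T^c]]$, a compact ring. We need three results of Cherbonnier and Colmez.
\begin{itemize}
\item[(C1)] Each finite subset of $D^\dagger$ lies in a compact $\cO[[X]]$-module $\cC\subset D\cap(V^\circ\otimes\At_c)$, for some $c$, that is stable under $\psi$ and $\Gamma$. See \cite[\S I.6]{CC} and \cite[Ch.~II]{Col1}.
\item[(C2)] Let $e_1,e_2$ be a basis of $D^\dagger$. For $s_0$ large, the elements $f_l=(1+X)\varphi^{s_0}(e_l)$ form a basis of $(D^\dagger)^{\psi=0}$ over $\bigcup_c\Lambda_c[1/T]$. On $\cC^{\psi=0}$, the coordinates are continuous maps to one module $T^{-c}\Lambda_c$, and the expansions converge with a uniform radius of overconvergence. See \cite[\S V.1]{Col2}.
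\item[(C3)] There is a continuous linear map $\beta$ from $\cF_v^*$ to a scalar multiple of some $\cC$ such that, for all $\chi$ of sufficiently large conductor,
\[
z(\eta_v(\chi,j))=\pm\ell_{\chi,j}(\beta z),
\]
with a sign independent of $z$.
\end{itemize}
Statement (C3) is Colmez's formula for the duality in the Kirillov model \cite[\S VI.5]{Col2}. Up to a constant, $\beta$ is restriction to $\Zp$ on $\Pi_v^*=(D^\natural\boxtimes\mathbb P^1)[1/p]$. The Kirillov function of $\eta_v(\chi,j)$ is supported on $p^{-n}\Zp^\times$. Its value at $p^{-n}$ is a fixed constant times $h!\,p^{nh}\tau(\chi)t^{-j}\delta_1$. Colmez's formula pairs this value with $\varphi^{-n}\beta z$ by the residue and the trace $p^{-n}\mathrm{Tr}_{K_n/K}$, which gives (C3).

Applying (C2) to $(1-\varphi\psi)\beta z$ gives continuous linear maps $a_{v,l}:\cF_v^*\to(pT)^{-c}\Lambda_c$. For $\chi$ of large conductor, they satisfy
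\begin{equation}\label{eq:coord}
z(\eta_v(\chi,j))=\pm\sum_{l=1}^2a_{v,l}(z)(\chi x^j)\;\ell_{\chi,j}(f_l).
\end{equation}

\subsection{Stationary phase}
From now on, $\chi=\omega^{i-j}\chi_n$. The limit in the next proof is a case of Colmez's direct image under a local diffeomorphism \cite[Ch.~V]{Col1}, applied to the logarithm.

\begin{proposition}\label{phase}
Let $s_0$ be large. For each $j$, there is a basis $x_1,x_2$ of $V\otimes_K\bB$ such that $(\ell_{\chi,j}(f_l))_n$ represents $(\rho\otimes\Theta)(x_l)$.
\end{proposition}

\begin{proof}
Choose $\cC\subset V^\circ\otimes\At_c$ as in (C1), containing $e_1$ and $e_2$. Any $g\in\cC$ can be written as $g=\sum_{b=0}^{p-1}(1+X)^b\varphi(g_b)$ with $g_b\in\cC$. With $a_b=1+p^sb$, we have
\[
(1+X)\varphi^s(g)=\sum_b\sigma_{a_b}\Bigl((1+X)\varphi^{s+1}(\sigma_{a_b}^{-1}g_b)\Bigr).
\]
Start from $f_l=(1+X)\varphi^{s_0}(e_l)$ and iterate. For each $s\ge s_0$, we obtain a finite set $I_s\subset1+p\Zp$ and elements $g_{a,s}\in\cC$ with
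\begin{equation}\label{eq:decomp}
f_l=\sum_{a\in I_s}\sigma_a\bigl((1+X)\varphi^s(g_{a,s})\bigr).
\end{equation}
Define
\[
Y_s=\sum_{a\in I_s}a^j(1+X)^{\log_pa}\varphi^s(g_{a,s})\in V^\circ\otimes\At_{cp^s}.
\]

We first show that $Y_s$ converges. The sets $\mathcal W_B=V^\circ\otimes(p^B\At+X^B\At^+)$ are $\varphi$-stable $\At^+$-modules, and they form a basis of neighbourhoods of $0$. Passing from $Y_s$ to $Y_{s+1}$ replaces each $g=g_{a,s}$ by
\[
g'=\sum_ba_b^j\,(1+X)^{p^{-s}\log_pa_b}\,\varphi(\sigma_{a_b}^{-1}g_b).
\]
As $s\to\infty$, we have $a_b\to1$ and $p^{-s}\log_pa_b\to b$. Since $\cC$ is compact, there is an $s(B)$, independent of $s_0$, such that $g'-g\in\mathcal W_B$ for all $g\in\cC$ and $s\ge s(B)$. Hence $Y_s$ has a limit $x_l$, and
\begin{equation}\label{eq:close}
x_l-Y_s\in\varphi^s(\mathcal W_B)\qquad\text{for }s\ge\max(s_0,s(B)).
\end{equation}
Now $Y_{s_0}=\varphi^{s_0}(e_l)$. Taking $B$ large and $s_0\ge s(B)$, we see that $x_1,x_2$ is a basis of $V^\circ\otimes\At$ over $\cO\otimes\At$.

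We next compute $\ell_{\chi,j}(f_l)$. Fix $C$ with $p^C\ge2c$, so large that the $c_{C,h}$ are defined and bounded on $\cC$. Put $s=n-C$, with $n\ge2C$. Then $\chi(1+p^sb)=\zeta_C^b$, and therefore
\[
\sum_a\chi^{-1}(a)\,\iota\sigma_a(\zeta_ny)=\tau(\chi^{-1})\,\iota(y)\qquad\text{for }y\in K_C.
\]
Moreover, $\varphi^{-n}((1+X)\varphi^sg)=\zeta_ne^{t/p^n}\varphi^{-C}(g)$. So, uniformly for $g\in\cC$,
\[
\ell_{\chi,j}\bigl((1+X)\varphi^sg\bigr)=\sum_{b=0}^h\frac{h!\,p^{nb}}{(h-b)!}\,\iota c_{C,b}(g)=\rho(g(C))+O(p^n).
\]
For $a\in1+p\Zp$, the value of $(1+X)^{\log_pa}$ at $n$ is $\chi(a)$. Thus \eqref{eq:decomp} gives
\[
\ell_{\chi,j}(f_l)=\rho(Y_s(n))+O(p^n).
\]

Finally, fix $B$ and an overconvergent $x'\equiv x_l\pmod{p^B}$. For large $n$, \eqref{eq:close} provides $y\in V^\circ\otimes\At^+$ with
\[
x'-Y_s-\varphi^s(X)^By\in V^\circ\otimes(\At_{cp^s}\cap p^B\At).
\]
By \eqref{eq:est}, the coordinates of $x'(n)-Y_s(n)$ have valuation at least $\min\{(B-1)/2,\ B\ord_p(\zeta_C-1)\}$. Let $B\to\infty$.
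\end{proof}

\subsection{Quadratic twists}
Let $v$ and $w$ be non-ordinary places, possibly equal, with $V_w\cong V_v\otimes\epsilon$ for a character $\epsilon$. Comparing determinants gives $\epsilon^2=1$, so $m_v=m_w$. With matching lattices, tensoring with a basis vector of the $(\varphi,\Gamma)$-module of $\epsilon$ gives a linear isomorphism $\mathsf A:D_v^\dagger\to D_w^\dagger$. It satisfies $\varphi\mathsf A=\epsilon(p)\mathsf A\varphi$ and $\sigma_a\mathsf A=\epsilon(a)\mathsf A\sigma_a$. We indicate the place by a superscript on $\ell_{\chi,j}$ and $c_{n,h}$.

\begin{lemma}\label{twist}
After enlarging $K$, there is $\gamma\in K^\times$ such that, for $f\in(1+X)\varphi(D_v^\dagger)$, all $j$ and all large $n$,
\[
\ell^w_{\chi,j}(\mathsf Af)=\gamma\,\epsilon(p)^n\,\ell^v_{\chi,j}(f).
\]
\end{lemma}

\begin{proof}
As $p$ is odd, $\epsilon$ is tamely ramified. Hence $c^w_{n,h}(\mathsf Af)=\epsilon(p)^ng\,c^v_{n,h}(f)$ for some $g\in K_1^\times$ independent of $n$ and $h$. Up to a scalar, $g$ is the Gauss sum of $\epsilon$. The element $c^v_{n,h}(f)$ is a $K$-linear combination of the $\zeta_n^a$ with $a\equiv1\pmod p$. For such $a$, we have $\chi(a+p^{n-1}b)=\chi(a)\zeta_1^b$. So multiplication by $g$ multiplies the sum defining $\ell_{\chi,j}$ by $\gamma=\iota(g)$.
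\end{proof}

\section{Formulae for valuations and Iwasawa invariants}\label{s:proofs}

\begin{theorem}\label{main}
Theorem \ref{A} holds.
\end{theorem}

\begin{proof}
Keep $\chi=\omega^{i-j}\chi_n$, with $n$ of the given parity. Let $S$ be the set of non-ordinary places. Group these according to the class of $V_v$ up to twist. Let $S_0$ be a set of representatives, and let $d_v$ be the size of the class of $v\in S_0$.

\emph{Step 1: choice of bases.} Call $v\in S_0$ \emph{dihedral} if $V_v\cong V_v\otimes\epsilon$ with $\epsilon\ne1$. The corresponding operator $\mathsf A$ is not scalar, and its square is scalar by irreducibility. After enlarging $K$, rescaling $\mathsf A$ and choosing a lattice that it preserves, we may take a basis $e_{v,1},e_{v,2}$ of $D_v^\dagger$ on which $\mathsf A$ has eigenvalues $1$ and $-1$. At the other $v\in S_0$, take any basis. Transport these bases to the remaining places of $S$ by the twisting isomorphisms. Define $f_{v,l}$ as in (C2), using one large even $s_0$.

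By Lemma \ref{twist}, if $w$ is in the class of $v$, then $\ell^w_{\chi,j}(f_{w,l})$ is a constant multiple of $\ell^v_{\chi,j}(f_{v,l})$. The constant does not depend on $j$, or on $n$ in our parity class. If $v$ is dihedral, then one of the eigenvalues $\pm1$ differs from $\gamma\epsilon(p)^n$. After relabelling, the same lemma gives $\ell^v_{\chi,j}(f_{v,2})=0$ for all $j$ and all large $n$.

\emph{Step 2: an exact formula.} Let $\mathcal E^\dagger$ be the field of bounded overconvergent Laurent series in $T$ over $K$. The character $\chi x^j$ restricts to $\omega^i$ on $\mu_{p-1}$, so we project all coefficients to the $\omega^i$-component. Products of the maps $a_v$ and $a_{v,l}$ are continuous multilinear maps into a compact submodule of $\mathcal E^\dagger$. They therefore extend to $\widehat\bigotimes_v\cF_v^*$. Combine Theorem \ref{banach} with \eqref{eq:birch}, Lemma \ref{ordinary}, \eqref{eq:coord} and Step 1. For all $j$ and all large $n$, we obtain
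\begin{equation}\label{eq:exact}
\cL_j(\chi)=(\text{a $p$-adic unit})\cdot Q\bigl(\chi x^j;\ (\ell^v_{\chi,j}(f_{v,l}))_{v,l}\bigr).
\end{equation}
Here $Q$ is a polynomial over $\mathcal E^\dagger$, whose coefficients are evaluated at $\chi x^j$. It has one variable for each dihedral $v\in S_0$ and two for each other $v\in S_0$. It is homogeneous of degree $d_v$ in the variables at $v$. The polynomial $Q$ \emph{does not depend on $j$ or $n$}.

If $Q=0$, then alternative (1) holds. Suppose that $Q\ne0$. Fix $j$, and restrict $n$ to a class modulo $2[K:\Qp]$.

\emph{Step 3: a non-zero limit.} The substitution $\sigma_a\mapsto a^j(1+X)^{\log_pa}$, for $a\in1+p\Zp$, defines an embedding of fields $\kappa_j:\mathcal E^\dagger\to\bB$. For $g\in\mathcal E^\dagger$, the sequence $g(\chi x^j)$ represents $\Theta(\kappa_jg)$.

If $v$ is dihedral, then after enlarging $K$, the restriction of $V_v$ to $G_K$ is a sum of two characters with distinct Hodge--Tate weights. So $\rho_v$ factors through a one-dimensional quotient $\overline V_v$. Let $x_{v,l}$ be as in Proposition \ref{phase}. Since $\ell^v_{\chi,j}(f_{v,2})=0$, Proposition \ref{frob} shows that $x_{v,2}$ maps to zero in $\overline V_v\otimes\bB$. Hence $x_{v,1}$ maps to a basis. If $v$ is not dihedral, put $\overline V_v=V_v$.

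Let $\mathcal V=\bigotimes_{v\in S_0}\Sym^{d_v}\overline V_v$, and let $\rho:\mathcal V\to\Cp$ be the non-zero map given by multiplying the $\rho_v$. By \eqref{eq:exact} and Proposition \ref{phase}, the sequence $\cL_j(\chi)$, up to units, represents $(\rho\otimes\Theta)(x)$, where
\[
x=(\kappa_jQ)\bigl((x_{v,l})_{v,l}\bigr)\in\mathcal V\otimes_K\bB.
\]
The vectors substituted at $v$ form a basis of $\overline V_v\otimes\bB$, so $x\ne0$.

\emph{Step 4: independence of the periods.} By Proposition \ref{frob}, it remains to show that $\rho$ is injective on $\mathcal V\otimes\breve K$. Its kernel is a proper subspace stable under the inertia group $I_K$. So it suffices to show that $\mathcal V$ is absolutely irreducible under $I_K$.

Let $\mathbb G$ be the Zariski closure of the image of $G_{\Qp}$ in $\prod_v\PGL(V_v)$, where $v$ runs through the non-dihedral elements of $S_0$. Each $V_v$ is absolutely irreducible and not dihedral. Its projective image is infinite, because its Hodge--Tate weights are distinct. So $\mathbb G$ surjects onto each factor. No two of the $V_v$ are twists of each other, so Goursat's lemma shows that $\mathbb G$ surjects onto each pair of factors. As the factors are simple and non-abelian, $\mathbb G$ is the whole product.

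The closure of inertia is normal in $\mathbb G$ with abelian quotient, so it equals $\mathbb G$. Since $\mathbb G$ is connected, the same holds for $I_K$. Therefore $\mathcal V$ is absolutely irreducible under $I_K$, and alternative (2) holds.
\end{proof}

\begin{theorem}\label{rohrlich}
Theorem \ref{B} holds.
\end{theorem}

\begin{proof}
We have $m\ge1$, and $L(\frac32,\pi\otimes\chi)\ne0$ because its Euler product converges absolutely. This excludes alternative (1) of Theorem \ref{A} for every $i$, both parities, and every choice of $(\zeta_n)$. Hence $\cL_0(\omega^i\chi_n)\neq0$ for $n\gg0$.

The group $G_K$ has finitely many orbits on the compatible systems $(\zeta_n)$. By \eqref{eq:birch}, the vanishing of $\cL_0(\chi)$ depends only on the $G_K$-orbit of $\chi$. So only finitely many $\chi$ are exceptional.
\end{proof}

\begin{theorem}\label{MTthm}
Theorem \ref{C} holds.
\end{theorem}

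\begin{proof}
The computation in Proposition \ref{birch} applies equally to the newvectors. So for large $n$, the value $\chi_{n+1}(\theta_{n,i}(E))$ equals $\cL_0(\omega^i\chi_{n+1})$, up to a fixed non-zero constant and a root of unity. In alternative (1) of Theorem \ref{A}, Lemma \ref{mulambda} forces $\theta_{n,i}(E)=0$.

In alternative (2), restrict $n$ to a class modulo $M$. The valuation of $\chi_{n+1}(\theta_{n,i}(E))$ is then $A+Bp^{-n}$, for fixed $A,B\in\QQ$. Lemma \ref{mulambda} gives
\[
\mu(\theta_{n,i}(E))=\Bigl\lfloor A+Bp^{-n}-\frac1{p-1}\Bigr\rfloor,
\]
which is eventually a constant $\mu$. It also gives
\[
\lambda(\theta_{n,i}(E))=(p-1)(A-\mu)\,p^{n-1}+\frac{(p-1)B}{p}.\qedhere
\]
\end{proof}

\end{document}
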